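\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\tube}{{\mathcal T}_{\la^{-1/2}}}
\DeclareMathOperator{\Vol}{Vol}

\title[Long tubes and lower bounds for eigenfunctions]{Long Kakeya-Nikodym tubes, Jacobi fields and lower bounds for $L^1$-norms of eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, on an arbitrary compact manifold of dimension $d$, when the Sogge-Zelditch lower bound $\la^{-(d-1)/4}$ for $L^1$-norms of quasimodes can be improved by a power of the frequency $\la$. A quasimode which comes within a factor $L$ of this bound forces the existence of a long geodesic whose Jacobi fields, and the normalized volume of whose $\la^{-1/2}$-tube, are bounded by a fixed power of $L$. Conversely, every such geodesic carries such a quasimode. The theorem reaches times of order $\la^{1/2}$ and holds for all $L^p$-norms with $1\le p<2$. As a consequence, eigenfunctions obey a lower bound which is better by a power on every manifold without conjugate points, on every Riemannian product, and on every locally symmetric space of rank at least two.
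\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a smooth compact connected Riemannian manifold without boundary, of dimension $d=n+1\ge2$, with Laplacian $\Delta_g\ge0$. We call $u\in C^\infty(M)$ a \emph{quasimode of frequency $\la\ge1$ and width $\eta\in[0,1]$} if
\begin{equation}\label{qm}
\|u\|_{L^2(M)}=1,\qquad \|(\Delta_g-\la^2)u\|_{L^2(M)}\le\eta\la .
\end{equation}
Normalized eigenfunctions have width $0$. Put $\sigma(p)=\frac n2\bigl|\frac1p-\frac12\bigr|$. Sogge's estimates \cite{S88} and H\"older's inequality give
\begin{equation}\label{universal}
\|u\|_{L^p(M)}\ge c\la^{-\sigma(p)},\qquad 1\le p<2.
\end{equation}
For $p=1$ this is the bound of Sogge and Zelditch \cite{SZ}. It is attained by the highest weight spherical harmonics.

We shall show that the extent to which \eqref{universal} can be improved is governed by two classical quantities. For a unit speed geodesic $\gamma:\R\to M$ and $T\ge0$, let
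$$J(\gamma,T)=\sup\bigl\{|V(t)|+|V'(t)|:\ 0\le t\le T,\ |V(0)|+|V'(0)|\le1\bigr\},$$
where $V$ runs over the normal Jacobi fields along $\gamma$. Let $\tube(S)$ denote the $\la^{-1/2}$-neighborhood of $S\subset M$, and put
$$\V_\la(\gamma,T)=\la^{n/2}\Vol\tube\bigl(\gamma([0,T])\bigr).$$
A Kakeya-Nikodym tube of unit length has $\V_\la\approx1$. A long geodesic can have small $\V_\la$ only if it keeps retracing itself to within $\la^{-1/2}$. Finally, set
\begin{equation}\label{defD}
\D_\la(T)=\inf_\gamma\,\bigl(J(\gamma,T)+\V_\la(\gamma,T)\bigr),
\end{equation}
which is a nondecreasing function of $T$. Our main result is the following.

\begin{theorem}\label{main}
Let $1\le p<2$. There are constants $A=A(d,p)$ and $C=C(M,g,p)$ with the following properties.

{\rm(i)} If $u$ is a quasimode of frequency $\la$ and width $\eta$, and $D=C\bigl(1+\la^{\sigma(p)}\|u\|_{L^p}\bigr)^A$, then
\begin{equation}\label{inverse}
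\D_\la\bigl(D^{-1}\min(\eta^{-1},\la^{1/2})\bigr)\le D.
\end{equation}

{\rm(ii)} Conversely, suppose that $\D_\la(T)\le D$ and $CD^A\le T\le\la^{1/2}$. Then there is a quasimode $u$ of frequency $\mu$, $|\mu-\la|\le C$, and width $CD^A/T$ such that
$$\|u\|_{L^p(M)}\le CD^A\la^{-\sigma(p)}.$$
\end{theorem}

\begin{corollary}\label{criterion}
For each $1\le p<2$ the following are equivalent.

{\rm(a)} There are $0<\kappa<\frac12$ and $\delta>0$ such that, for large $\la$, every quasimode of frequency $\la$ and width $\la^{-\kappa}$ satisfies $\|u\|_{L^p}\ge\la^{-\sigma(p)+\delta}$.

{\rm(b)} There are $0<\kappa<\frac12$ and $\delta>0$ such that $\D_\la(\la^\kappa)\ge\la^\delta$ for large $\la$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{criterion}]
Fix $\kappa<\kappa'<\frac12$. Assume (b), let $u$ have width $\la^{-\kappa'}$, and let $D$ be as in (i). Either $D\ge\la^{\kappa'-\kappa}$, or \eqref{inverse} gives $D\ge\D_\la(\la^\kappa)\ge\la^\delta$. In both cases $\la^{\sigma(p)}\|u\|_{L^p}$ exceeds a fixed positive power of $\la$.

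Assume (a), and let $D=\D_\la(\la^{\kappa'})$. Either $CD^A\ge\frac12\la^{\kappa'-\kappa}$, or (ii) provides a quasimode to which (a) applies, so that $CD^A\ge\frac12\la^\delta$. In both cases $D$ exceeds a fixed positive power of $\la$.
\end{proof}

Condition (b) is easy to check in large classes of manifolds, and there we obtain an exponent which does not depend on the metric.

\begin{theorem}\label{power}
Let $1\le p<2$. Assume that $(M,g)$ has no conjugate points, or that every geodesic carries a nonzero parallel normal Jacobi field. Then there are $\delta=\delta(d,p)>0$ and $c>0$ such that every quasimode satisfies
\begin{equation}\label{gain}
\|u\|_{L^p(M)}\ge c\,\la^{-\sigma(p)}\min(\eta^{-1},\la^{1/2})^{\delta}.
\end{equation}
In particular, normalized eigenfunctions satisfy $\|e_\la\|_{L^1(M)}\ge c\la^{-\frac{d-1}4+\frac\delta2}$.
\end{theorem}

The first hypothesis includes all metrics of nonpositive curvature. The second holds for locally symmetric spaces of rank at least two, and for every product $M_1\times M_2$ of manifolds of positive dimension, whatever the factors may be.

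When $D$ stays bounded, Theorem \ref{main} identifies the exact obstruction to a qualitative improvement.

\begin{corollary}\label{stable}
Let $1\le p<2$. There is a sequence of quasimodes with $\la\to\infty$, $\eta\to0$ and $\|u\|_{L^p}=O(\la^{-\sigma(p)})$ if and only if there is a closed geodesic along which all normal Jacobi fields are bounded.
\end{corollary}

Let us compare these statements with earlier work. Lower bounds for $L^1$-norms arose in the study of nodal sets \cite{SZ}, \cite{CM}. Blair and Sogge \cite{BS15} proved that $\la^{n/4}\|e_\la\|_{L^1}\to\infty$ in nonpositive curvature, and they later obtained a logarithmic rate \cite{BS18}. For spectral windows of width $1/\log\la$, Huang and Sogge \cite{HS} obtained the factor $(\log\la)^{n/4}$ in nonpositive curvature and every power of $\log\la$ in negative curvature. Zhang's estimates \cite{Z}, which also rest on Jacobi fields, yield the factor $(\log\la)^{n/4}$ without conjugate points and logarithmic factors on products. Sogge \cite{S24} asked how far the lower bounds can be improved in negative curvature, for such quasimodes or for eigenfunctions. He had shown in \cite{S15} that an eigenfunction saturating \eqref{universal} must be large on part of a unit length tube. Theorem \ref{main}(i) may be viewed as a quantitative, long time form of that statement.

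The improvements just listed are deduced by H\"older's inequality from upper bounds for $L^q$-norms with $q>2$. Those bounds require control of the wave group on all data at once, which is available only for times $O(\log\la)$. A lower bound, however, needs just one test function. We use a Kakeya-Nikodym estimate to find a single Gaussian beam which correlates with $u$. We then follow that beam until the first moment at which it spreads. Before that moment the Gaussian approximation is accurate, regardless of what other geodesics do, and so the time can be as long as $\la^{1/2}$. At that moment the beam is small in $L^{p'}$, so that $u$ is large in $L^p$.

We should say what is not achieved here. The exponent $\delta$ is small and we do not compute it. Zelditch's problem \cite{Zel} of showing that $\|e_\la\|_{L^1}\ge c$ on compact hyperbolic manifolds remains open. We obtain no new upper bounds for $q>2$. Also, the converse statements concern quasimodes, so we do not claim that (b) is necessary for a power improvement for exact eigenfunctions.

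Several of our tools are classical. Gaussian beams go back to Babich and Lazutkin \cite{BL} and Ralston \cite{R}. Error bounds in terms of the linearized flow appear in Combescure and Robert \cite{CR}, and a phase space approach to Kakeya-Nikodym norms is developed by Blair \cite{B}. Quasimodes built by averaging a wave packet in time were used, for instance, by Brooks \cite{Br}. The Jacobi field inequality in \S6 comes from Green's argument \cite{G}.

The paper is arranged as follows. In \S2 we reduce matters to a smooth test function on one short tube. In \S3 we prove a conservation law for the pairing of a quasimode with a Gaussian beam along an arbitrarily long geodesic. Part (i) of Theorem \ref{main} is proved in \S4 and part (ii) in \S5. The geometric consequences are derived in \S6.

\section{Reduction to a single tube}

Given a geodesic $\gamma$, choose a parallel orthonormal normal frame $E_1,\dots,E_n$ and let
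$$F(s,x)=\exp_{\gamma(s)}\textstyle\sum_j x_jE_j(s),\qquad s\in\R,\quad |x|<r_0 .$$
We fix $r_0<1/2$, much smaller than the injectivity radius, so that for every $\gamma$ the map $F$ is a local diffeomorphism which is injective on each slab $\{|s-s_0|\le r_0\}$. We give the cylinder the pulled back metric. Its coefficients and their derivatives are bounded uniformly in $\gamma$ and $s$, and we write $\langle\cdot,\cdot\rangle$ for its $L^2$ product. If $u$ is a quasimode and $U=u\circ F$, then on every slab of unit length
\begin{equation}\label{slab}
\|U\|_{L^2}\le C,\qquad \|(\Delta_g-\la^2)U\|_{L^2}\le C\eta\la .
\end{equation}
Fix $\zeta\in C_0^\infty(\{|x|<r_0\})$ with $0\le\zeta\le1$ and $\zeta=1$ for $|x|\le r_0/2$. We write $y=\la^{1/2}x$, and for a function $\Psi(s,y)$ we put
$$\B\Psi(s,x)=\la^{n/4}e^{i\la s}\zeta(x)\Psi(s,\la^{1/2}x).$$

In this section and in \S4 we fix $p$ and $u$, and we set
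$$L=1+\la^{\sigma(p)}\|u\|_{L^p},\qquad D=CL^A,\qquad T=D^{-1}\min(\eta^{-1},\la^{1/2}).$$
The notation $X\lessapprox Y$ means $X\le C_1L^{A_1}Y$, where $A_1$ depends only on $d,p$, and $C_1$ only on $M,g,p$. Neither depends on the constants $C,A$ in $D$, which are chosen last. Since finitely many such inequalities will occur, we may arrange that any quantity which is $\lessapprox D^{-1/2}$ is negligible compared with any quantity which is $\gtrapprox1$. If $T\le1$, then \eqref{inverse} holds as soon as $C$ is large. We therefore assume that $T\ge1$, so that
\begin{equation}\label{small}
\eta\le D^{-1},\qquad\la^{-1/2}\le D^{-1}.
\end{equation}

\begin{proposition}\label{tubeprop}
There are a geodesic $\gamma$ and a function $h\in C^\infty_0(\{|s|<r_0,\ |y|<2\})$ such that $|\langle U,\B h\rangle|\gtrapprox1$ and $\|h\|_{C^k}\lessapprox1$ for each fixed $k$.
\end{proposition}

We need two known results. The first is the quantitative version of the Kakeya-Nikodym theorem of \cite{BS15}.

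\begin{theorem}[Blair and Sogge \cite{BS17}]\label{KN}
Let $\frac{2(d+2)}d<q<\frac{2(d+1)}{d-1}$. There is $\theta=\theta(d,q)>0$ such that every $u$ satisfying \eqref{qm} with $\eta\le1$ obeys
$$\|u\|_{L^q(M)}\le C\la^{\sigma(q)}\Bigl(\sup_S\int_{\tube(S)}|u|^2\Bigr)^{\theta},$$
where $S$ runs over the geodesic segments of unit length.
\end{theorem}

The second is the standard description of the short time kernel. Let $P=\sqrt{\Delta_g}$, and fix $m\in C_0^\infty((-r_0,r_0))$ and $\beta\in C_0^\infty(\R)$ supported in $\frac12\le|t|\le2$. For $\la^{-1/2}\le\tau\le2r_0$, the operator
$$S_\tau=\int m(t)\beta(t/\tau)e^{it(P-\la)}\,dt$$
has kernel
\begin{equation}\label{kernel}
(\la/\tau)^{n/2}\sum_\pm e^{\pm i\la d_g(w,w')}a_\pm(w,w')+O(1).
\end{equation}
Here $a_\pm$ is supported where $\tau/4\le d_g\le4\tau$, and $|\nabla^ka_\pm|\le C_k\tau^{-k}$ uniformly in $\la$ and $\tau$. For $\tau\approx1$ this is \cite[Lemma 5.1.3]{Sbook}. In general one applies the Hadamard parametrix and stationary phase at frequency $\la\tau$ to the metrics $\tau^{-2}g$, which have uniformly bounded geometry. The remainder is then $O(\tau^{-n}(\la\tau)^{-N})$ for every $N$.

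\begin{proof}[Proof of Proposition \ref{tubeprop}]
Fix $q$ as in Theorem \ref{KN} and define $\vartheta$ by $\frac12=\frac{1-\vartheta}p+\frac\vartheta q$. Then $(1-\vartheta)\sigma(p)=\vartheta\sigma(q)$ and $1\le\|u\|_{L^p}^{1-\vartheta}\|u\|_{L^q}^\vartheta$. By Theorem \ref{KN}, some unit length tube carries mass $\gtrapprox1$. Cutting it into boundedly many pieces, we find a geodesic $\gamma$ and a cutoff $\omega=\omega_1(s)\omega_2(\la^{1/2}x)$, with $0\le\omega_j\le1$ fixed and $\omega$ supported in $|s|\le r_0/2$, $|y|<2$, such that
$$\alpha=\int\omega|u|^2\gtrapprox1.$$
Let $f=\omega u$, regarded as a function on $M$. Then $\|f\|_{L^2}\le1$ and $\|f\|_{L^1}\le C\la^{-n/4}$.

Choose a real $\rho\in\mathcal S(\R)$ with $\rho(0)=1$ and $\hat\rho$ supported in $(-r_0/2,r_0/2)$. Since $\|(P-\la)u\|_{L^2}\le\eta$, we have $\|\rho(P-\la)u-u\|_{L^2}\le C\eta$. Hence $\alpha=\langle f,u\rangle\le\|\rho(P-\la)f\|_{L^2}+C\eta$, and \eqref{small} gives
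$$\langle\rho^2(P-\la)f,f\rangle\ge\alpha^2/4 .$$
Write $\rho^2(P-\la)=\int m(t)e^{it(P-\la)}dt$. A smooth cutoff to $|t|\le2r$ produces an operator of norm $O(r)$ on $L^2$. We take $r=c\alpha^2$ with $c$ small, and decompose the rest dyadically into $O(1/r)$ operators $S_\tau$ with $\tau\ge r$. For one of them, $|\langle S_\tau f,f\rangle|\gtrapprox1$. In view of the bound for $\|f\|_{L^1}$, there is a point $w_0=F(s_0,x_0)$ in the support of $\omega$ with $|S_\tau f(w_0)|\gtrapprox\la^{n/4}$. The remainder in \eqref{kernel} contributes $O(\la^{-n/4})$ to this, and $\tau\gtrapprox1$. So for one choice of sign,
\begin{equation}\label{pair}
\la^{n/4}\Bigl|\int e^{\pm i\la d_g(w_0,w)}a_\pm(w_0,w)\,\omega(w)u(w)\,dw\Bigr|\gtrapprox1.
\end{equation}

On the support of the integrand, $w=F(s,x)$ with $|x|,|x_0|\le2\la^{-1/2}\ll\tau$, and therefore $|s-s_0|\approx\tau$. In this region the derivatives of order $k$ of
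$$G=d_g\bigl(F(s_0,x_0),F(s,x)\bigr)-|s-s_0|$$
are $O(\tau^{1-k})$. By the first variation formula, $G$ and its gradient in $(x,x_0)$ vanish at $x=x_0=0$. Taylor's formula then shows that the derivatives of order $k$ of $\la G$ with respect to $(s,y)$ are $O(\tau^{-1-k})$. We split \eqref{pair} according to the sign of $s-s_0$. In each part the test function has the form $\la^{n/4}e^{\pm i\la s}h(s,y)$, with $h$ as in the statement. Reversing the orientation of $\gamma$ if necessary, we obtain the proposition.
\end{proof}

\section{Gaussian beams along long geodesics}

Let $R(s)$ be the real symmetric matrix for which the normal Jacobi equation in the frame $E_j$ reads $V''+RV=0$. In Fermi coordinates,
$$g^{ss}=1+Rx\cdot x+O(|x|^3),\qquad g^{sj}=O(|x|^2),\qquad g^{jk}=\delta_{jk}+O(|x|^2),$$
and the coefficients of the first order terms of $\Delta_g$ are $O(|x|)$. Substituting, we find that
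\begin{equation}\label{conj}
(\Delta_g-\la^2)\B\Psi=\la\,\B\Bigl(-2i\partial_s-\sum_j\partial_{y_j}^2+Ry\cdot y\Bigr)\Psi+\mathcal E,
\end{equation}
where
\begin{equation}\label{err}
|\mathcal E|\le C\la^{n/4}(1+|y|)^3\Bigl(\la^{1/2}\sum_{|\nu|\le2}|\partial_y^\nu\Psi|+\sum_{|\nu|\le1}|\partial_s\partial_y^\nu\Psi|+|\partial_s^2\Psi|\Bigr).
\end{equation}
The terms of size $\la^{1/2}$ come from the cubic part of $g^{ss}$, from $g^{sj}$, from the first order term in $\partial_s$, and from $\nabla\zeta$.

The operator in parentheses in \eqref{conj} has explicit null solutions. Let $Y$ be the complex matrix solving $Y''+RY=0$ with $Y(0)=I$ and $Y'(0)=iI$. Conservation of Wronskians gives
\begin{equation}\label{wr}
Y^TY'=Y'^TY,\qquad Y^*Y'-Y'^*Y=2iI .
\end{equation}
In particular $|v|^2\le|Yv|\,|Y'v|$, so $Y$ is invertible and $\|Y^{-1}\|\le\|Y'\|$. The matrix $\Gamma=Y'Y^{-1}$ is symmetric, with $\operatorname{Im}\Gamma=(YY^*)^{-1}$. We put
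$$\Lambda(s)=\|Y(s)\|+\|Y'(s)\|\ge2 .$$
Then $J(\gamma,T)\approx\sup_{[0,T]}\Lambda$, and $\Lambda(s+t)\le C\Lambda(s)$ for $|t|\le1$.

For $z\in\R^{2n}$ let $q(s)$ be the real solution of $q''+Rq=0$ with $(q(0),q'(0))=z$. Using a continuous branch of the square root, define
$$\psi_z(s,y)=(\det Y)^{-1/2}\exp i\bigl(\tfrac12\Gamma(y-q)\cdot(y-q)+q'\cdot(y-q)+\tfrac12q'\cdot q\bigr).$$
Since $\Gamma'+\Gamma^2+R=0$, this function satisfies
\begin{equation}\label{schr}
2i\partial_s\psi_z=\Bigl(-\sum_j\partial_{y_j}^2+Ry\cdot y\Bigr)\psi_z .
\end{equation}
Its modulus is $|\det Y|^{-1/2}\exp(-\frac12|Y^{-1}(y-q)|^2)$. Consequently
\begin{equation}\label{norms}
\|\psi_z(s,\cdot)\|_{L^r(\R^n)}=C_r|\det Y(s)|^{\frac1r-\frac12},\qquad2\le r\le\infty.
\end{equation}
Moreover $\|\Gamma\|\le\Lambda^2$, $|\det Y|^{-1}\le\Lambda^n$ and $|q|+|q'|\le2\Lambda|z|$. Differentiating in $y$, and using \eqref{schr} for the derivatives in $s$, we obtain
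\begin{equation}\label{ptw}
|\partial_s^j\partial_y^\nu\psi_z(s,y)|\le C\bigl((1+|z|)\Lambda(s)\bigr)^{B}(1+|y|)^{-N},
\end{equation}
where $B$ depends only on $d,j,\nu,N$.

When $\Lambda$ is large the beam is strongly stretched, but it may be focused in some direction at a given instant. The next lemma shows that focusing cannot persist. No assumption on conjugate points is made.

\begin{lemma}\label{det}
There is $c>0$ such that, for every $\gamma$ and $s_0$, the inequality $|\det Y|\ge c\Lambda(s_0)$ holds on a subinterval of $[s_0,s_0+1]$ of length $c$.
\end{lemma}

\begin{proof}
Let $Q=(Y^*Y+Y'^*Y')(s_0)$. By \eqref{wr}, $Q\ge2I$, whence $\det Q\ge\|Q\|\ge\Lambda(s_0)^2/4$. The matrix $X=YQ^{-1/2}$ solves the Jacobi equation and satisfies
\begin{equation}\label{norml}
(X^*X+X'^*X')(s_0)=I,\qquad H=-i(X^*X'-X'^*X)\ge0,
\end{equation}
where $H$ is independent of $s$. The data consisting of a frame at $\gamma(s_0)$ and of initial values for $X$ satisfying \eqref{norml} form a compact set, and $\det X$ is uniformly Lipschitz on $[s_0,s_0+1]$. It therefore suffices to show that, for every solution satisfying \eqref{norml}, the zeros of $\det X$ are isolated.

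Suppose that $X(s_k)v_k=0$, with $|v_k|=1$, $s_k\to s_*$, $s_k\ne s_*$ and $v_k\to v$. Then $X(s_*)v=0$, so $v^*Hv=0$, and hence $Hv=0$. Evaluating the identity $v^*Hv_k=0$ at $s_k$ gives
$$(X(s_k)v)^*X'(s_k)v_k=0 .$$
Dividing by $s_k-s_*$ and letting $k\to\infty$, we get $X'(s_*)v=0$. Thus $Xv\equiv0$, which contradicts \eqref{norml}.
\end{proof}

For a quasimode $u$ and $\chi\in C_0^\infty(\R)$, put
$$I_z(\chi)=\bigl\langle U,\B(\chi(s)\psi_z)\bigr\rangle .$$
The following conservation law says that $I_z(\chi)$ essentially depends only on $\int\chi$.

\begin{lemma}\label{cons}
Let $T'\ge0$, and let $\chi\in C_0^\infty(\R)$ be supported in $[-1,T'+1]$ with $\int\chi=0$. If $K=(1+|z|)\sup_{[0,T']}\Lambda$, then
$$|I_z(\chi)|\le CK^B\Bigl((T'+1)(\eta+\la^{-1/2})\|\chi\|_{L^1}+(T'+1)^{1/2}\la^{-1}\|\chi\|_{H^1}\Bigr),$$
where $B$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the compactly supported primitive of $\chi$, so that $|\Theta|\le\|\chi\|_{L^1}$. By \eqref{conj} and \eqref{schr},
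\begin{equation}\label{comm}
(\Delta_g-\la^2)\B(\Theta\psi_z)=-2i\la\,\B(\chi\psi_z)+\mathcal E .
\end{equation}
We pair this with $U$ and integrate by parts on the cylinder to get
$$2\la|I_z(\chi)|\le\bigl|\langle(\Delta_g-\la^2)U,\B(\Theta\psi_z)\rangle\bigr|+|\langle U,\mathcal E\rangle| .$$
On the slab $k\le s\le k+1$, the bounds \eqref{norms}, \eqref{err} and \eqref{ptw} give
$$\|\B(\Theta\psi_z)\|_{L^2}\le C\|\chi\|_{L^1},\qquad\|\mathcal E\|_{L^2}\le CK^B\bigl(\la^{1/2}\|\chi\|_{L^1}+\|\chi\|_{H^1(k,k+1)}\bigr).$$
Now use \eqref{slab} and sum over the $O(T'+1)$ relevant values of $k$, applying the Cauchy-Schwarz inequality to the last term.
\end{proof}

\section{The inverse theorem}

We now prove Theorem \ref{main}(i). We keep the conventions of \S2 and take $\gamma$ and $h$ from Proposition \ref{tubeprop}. Fix a nonnegative $\chi_*\in C_0^\infty((-1,1))$ with integral $1$.

\subsection*{Selecting one beam}
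Up to a phase, $\psi_z(s,\cdot)$ is obtained from $\psi_0(s,\cdot)$ by translating by $q(s)$ and modulating by $q'(s)$. The map $z\mapsto(q(s),q'(s))$ is linear and preserves volume. The inversion formula for the windowed Fourier transform therefore gives
$$h(s,y)=\int_{\R^{2n}}\chi_z(s)\psi_z(s,y)\,dz,\qquad\chi_z(s)=c_n\int h(s,y)\overline{\psi_z(s,y)}\,dy .$$
For $|s|\le1$ the functions $\psi_0(s,\cdot)$ lie in a bounded subset of $\mathcal S(\R^n)$, and $|q(s)|+|q'(s)|\approx|z|$. Integrating by parts, and using \eqref{schr} for the derivative in $s$, we find that
$$|\chi_z|+|\chi_z'|\lessapprox(1+|z|)^{-2n-1}.$$
We have $\langle U,\B h\rangle=\int I_z(\chi_z)\,dz$ and $|I_z(\chi_z)|\le C\|\chi_z\|_{L^\infty}$. The part of this integral over $|z|\ge Z$ is thus $\lessapprox Z^{-1}$. It follows from Proposition \ref{tubeprop} that there is a point $z$ with $|z|\lessapprox1$ and $|I_z(\chi_z)|\gtrapprox1$. We fix this $z$ and omit it from $I_z$ and $\psi_z$.

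Apply Lemma \ref{cons} with $T'=0$ to $\chi_z-(\int\chi_z)\chi_*$. By \eqref{small} the resulting bound is $\lessapprox D^{-1}$. Since $|\int\chi_z|\lessapprox1$, we conclude that
\begin{equation}\label{flux}
\e=|I(\chi_*)|\gtrapprox1 .
\end{equation}

\subsection*{The Jacobi fields}
For each $t\ge0$, Lemma \ref{det} provides a nonnegative $\chi^t$, of integral $1$ and with uniformly bounded $C^1$ norm, which is supported in a part of $[t,t+1]$ where $|\det Y|\ge c\Lambda(t)$. By \eqref{norms} and scaling,
$$\|\B(\chi^t\psi)\|_{L^{p'}}\le C\la^{\sigma(p)}\Lambda(t)^{\frac12-\frac1p}.$$
H\"older's inequality then gives
\begin{equation}\label{spread}
|I(\chi^t)|\le C_2L\,\Lambda(t)^{\frac12-\frac1p}.
\end{equation}
Let $\Lambda_*$ be the smallest number $\ge3$ with $C_2L\Lambda_*^{\frac12-\frac1p}\le\e/4$. By \eqref{flux}, $\Lambda_*\lessapprox1$.

Suppose that $0\le T'\le T$ and that $\Lambda\le\Lambda_*$ on $[0,T']$. Let $\chi\ge0$ have integral $1$ and support in $[-1,T'+1]$, with $\|\chi\|_{H^1}\le C\la^{3/4}$. The definition of $T$ gives
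$$(T+1)(\eta+\la^{-1/2})\le4D^{-1},\qquad(T+1)^{1/2}\la^{-1/4}\le2D^{-1/2}.$$
Lemma \ref{cons}, applied to $\chi-\chi_*$, therefore shows that $|I(\chi)-I(\chi_*)|\lessapprox D^{-1/2}$. Hence
\begin{equation}\label{persist}
|I(\chi)|\ge\e/2 .
\end{equation}

Recall that $\Lambda(0)=2$. If $\Lambda$ took the value $\Lambda_*$ for the first time at some $T'\le T$, then \eqref{persist} with $\chi=\chi^{T'}$ would contradict \eqref{spread}. So $\Lambda<\Lambda_*$ on $[0,T]$, and
\begin{equation}\label{Jb}
J(\gamma,T)\lessapprox1 .
\end{equation}

\subsection*{The volume of the tube}
We may now use \eqref{persist} with $T'=T$ and $\chi(s)=\la^{1/2}\chi_*(\la^{1/2}(s-t))$, for any $t\in[0,T]$. On the support of $\chi$ the map $F$ is injective, and $\la^{1/2}d_g(F(s,x),\gamma(t))\le1+|y|$. By \eqref{ptw} with $N=d+1$, we obtain
\begin{equation}\label{balls}
1\lessapprox\la^{\frac12+\frac n4}\int_M|u(w)|\bigl(1+\la^{1/2}d_g(w,\gamma(t))\bigr)^{-d-1}dw,\qquad0\le t\le T.
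\end{equation}
In other words, $u$ is large near every point of this long geodesic.

Let $w_1,\dots,w_\ell$ be a maximal $\la^{-1/2}$-separated subset of $\gamma([0,T])$, and put $v=\ell\la^{-1/2}$. Comparing volumes of balls gives $\V_\la(\gamma,T)\approx v$. The function
$$W(w)=\sum_j\bigl(1+\la^{1/2}d_g(w,w_j)\bigr)^{-d-1}$$
satisfies $\|W\|_{L^\infty}\le C$ and $\|W\|_{L^1}\le C\ell\la^{-d/2}=Cv\la^{-n/2}$. Summing \eqref{balls} over the points $w_j$, we get
$$v\lessapprox\la^{n/4}\|u\|_{L^p}\|W\|_{L^{p'}}\le CL\,\la^{\frac n4-\sigma(p)-\frac n{2p'}}v^{1/p'}=CL\,v^{1/p'}.$$
Hence $\V_\la(\gamma,T)\lessapprox1$. Together with \eqref{Jb}, this proves \eqref{inverse} once $C$ and $A$ are chosen large enough. \qed

\section{Construction of quasimodes}

We turn to Theorem \ref{main}(ii). Choose $\gamma$ with $J(\gamma,T)+\V_\la(\gamma,T)\le2D$. The hypothesis on $T$ allows us to assume that any fixed power of $D$ is small compared with $T\le\la^{1/2}$. Below, $B$ denotes an exponent depending only on $d$.

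Fix a nonzero $\chi\in C_0^\infty((0,r_0))$. For $0\le t\le T/2$, the function $\B(\chi(s-t)\psi_0)$ is supported in a slab on which $F$ is injective, and so it defines a function $v(t)$ on $M$. Put
$$\omega(w)=1+\la^{1/2}d_g\bigl(w,\gamma([0,T])\bigr).$$
On the support of $v(t)$ we have $\omega\le1+|y|$. By \eqref{norms} and \eqref{ptw},
\begin{equation}\label{vb}
\|v(t)\|_{L^2}\approx1,\qquad\|\partial_tv(t)\|_{L^2}\le C,\qquad\|\omega^dv(t)\|_{L^2}\le CD^B .
\end{equation}
The lower bound holds because $D^B\ll\la^{1/2}$, so that most of the mass of $\psi_0$ lies where $\zeta=1$. The computation \eqref{comm}, with $\chi(s-t)$ in place of $\Theta$, gives
\begin{equation}\label{veq}
(\Delta_g-\la^2)v(t)=2i\la\,\partial_tv(t)+e(t),\qquad\|e(t)\|_{L^2}\le C\la^{1/2}D^B .
\end{equation}

Fix a nonzero $\phi\in C_0^\infty((0,\frac12))$, and for $\tau\in\R$ let
$$u_\tau=\int e^{i\tau t}\phi(t/T)v(t)\,dt .$$
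By \eqref{veq} and an integration by parts,
$$f_\tau=(\Delta_g-\la^2-2\la\tau)u_\tau=\int e^{i\tau t}\bigl(\phi(t/T)e(t)-2i\la T^{-1}\phi'(t/T)v(t)\bigr)\,dt .$$
Since $T\le\la^{1/2}$, the integrand has $L^2(M)$ norm at most $C\la D^B/T$. We apply Plancherel's theorem in $t$ to each of the following terms and use \eqref{vb}:
$$\int\Bigl(\tau^2\|u_\tau\|_{L^2}^2+\frac{\|\omega^du_\tau\|_{L^2}^2}{D^{2B}}+\frac{T^2\|f_\tau\|_{L^2}^2}{\la^2D^{2B}}\Bigr)d\tau\le CT\le C'\int\|u_\tau\|_{L^2}^2\,d\tau .$$
So there is a $\tau$ with $u_\tau\ne0$ at which the integrand on the left is at most $2C'\|u_\tau\|^2_{L^2}$. Let $u=u_\tau/\|u_\tau\|_{L^2}$ and $\mu=(\la^2+2\la\tau)^{1/2}$. Then $|\mu-\la|\le C$, the function $u$ is a quasimode of frequency $\mu$ and width $CD^B/T$, and $\|\omega^du\|_{L^2}\le CD^B$.

It remains to bound $\|u\|_{L^p}$. By the covering used at the end of \S4, the set $\{\omega\le2^k\}$ has volume at most $C2^{kd}\la^{-n/2}\V_\la(\gamma,T)$. Hence $\int\omega^{-2d}\le CD\la^{-n/2}$. If $\frac1r=\frac1p-\frac12$, then $r\ge2$, and so
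$$\|u\|_{L^p}\le\|\omega^du\|_{L^2}\|\omega^{-d}\|_{L^r}\le CD^B\bigl(D\la^{-n/2}\bigr)^{1/r}\le CD^{B+1}\la^{-\sigma(p)}.$$
This completes the proof of Theorem \ref{main}. \qed

\section{Geometric consequences}

\begin{lemma}\label{green}
Under either hypothesis of Theorem \ref{power}, there is $c>0$ such that $J(\gamma,T)\ge cT^{1/2}$ for all $\gamma$ and all $T\ge2$.
\end{lemma}

\begin{proof}
If $V$ is a parallel normal Jacobi field of unit length, then $tV$ is also a Jacobi field, and $J(\gamma,T)\ge T$.

Suppose instead that there are no conjugate points. Write $Y=Y_1+iY_2$ with $Y_1,Y_2$ real. Then $Y_2(t)$ is invertible for $t\ne0$. The Wronskian identities show that $N=Y_2^{-1}Y_1$ is symmetric, with $N'=-(Y_2^TY_2)^{-1}$. For $t>0$ the matrix $N(t)-N(-1)$ is invertible, since a vector $v\neq0$ in its kernel would give a nonzero Jacobi field $Y_1v-Y_2N(t)v$ vanishing at both $-1$ and $t$. As $N(t)=t^{-1}I+O(1)$ near $0$, this matrix is positive definite for small $t>0$, and hence for all $t>0$. Therefore
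$$\frac{T-1}{J(\gamma,T)^2}\,I\le\int_1^T(Y_2^TY_2)^{-1}dt=N(1)-N(T)\le N(1)-N(-1).$$
The right side is bounded uniformly in $\gamma$, by compactness of the frame bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
Let $T_0=\min(\eta^{-1},\la^{1/2})$, and let $D$ be as in Theorem \ref{main}(i). Either $T_0/D<2$, or \eqref{inverse} and Lemma \ref{green} give $D\ge c(T_0/D)^{1/2}$. In both cases $D\ge cT_0^{1/3}$. Combined with \eqref{universal}, this is \eqref{gain} with $\delta=1/(3A)$.
\end{proof}

Let us check that the examples mentioned in \S1 satisfy the second hypothesis. In a locally symmetric space of rank at least two, every geodesic lies in an immersed totally geodesic flat plane, and a unit normal to the geodesic within that plane is a parallel Jacobi field. In a product, let $\gamma=(\gamma_1,\gamma_2)$ have component speeds $a_1$ and $a_2$. If both are nonzero, we take the field $(a_2\dot\gamma_1/a_1,-a_1\dot\gamma_2/a_2)$. If one component is constant, we take any fixed nonzero vector tangent to that factor.

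\begin{proof}[Proof of Corollary \ref{stable}]
If there is a closed geodesic with bounded normal Jacobi fields, then $\D_\la(T)$ is bounded uniformly in $\la$ and $T$. Theorem \ref{main}(ii) with $T=\la^{1/2}$ then provides the required quasimodes.

Conversely, given such a sequence of quasimodes, part (i) provides geodesics $\gamma_k$, times $T_k\to\infty$ and a constant $D$ such that $J(\gamma_k,T_k)+\V_{\la_k}(\gamma_k,T_k)\le D$. After passing to a subsequence, $\gamma_k$ converges to a geodesic $\gamma$ whose normal Jacobi fields are bounded on $[0,\infty)$.

Suppose that $\gamma$ is not closed, and fix $T$. The segment $\gamma|_{[0,T]}$ has only finitely many self-intersections, so it contains finitely many short closed arcs with disjoint images and total length at least $T/2$. For large $k$ the corresponding arcs of $\gamma_k$ have disjoint $\la_k^{-1/2}$-tubes. Thus $D\ge cT$, with $c$ independent of $T$, which is impossible for large $T$. So $\gamma$ is closed. Its linearized Poincar\'e map is symplectic and has bounded positive powers, hence also bounded negative powers. The normal Jacobi fields are therefore bounded on all of $\R$.
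\end{proof}

\end{document}
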